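\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Wave maps with fractional derivatives of white noise]{Wave maps with fractional derivatives of white noise and invariance of the Gibbs measure}
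\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{1+1}$ to a compact symmetric space, such as a sphere, with initial data built from derivatives of order $\gamma\ge0$ of white noise. The problem is subcritical for $\gamma<1/2$, and in this whole range we construct a global solution map which is continuous on rough paths. The solutions with mollified data converge for all times if $\gamma<1/4$. For spheres, the variance of the cubic term diverges if $\gamma\ge1/4$. For $\gamma=0$ we prove that the Gibbs measure is invariant. This solves the Gibbs measure problem for all compact symmetric spaces. It had been solved for Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M\subset\R^D$ be a compact Riemannian manifold with second fundamental form $\mathrm{II}$. The subject of this paper is the wave maps equation
\begin{align}\label{wm}
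\begin{gathered}
\pa_t^2\phi-\pa_x^2\phi=\mathrm{II}_\phi(\pa_t\phi,\pa_t\phi)-\mathrm{II}_\phi(\pa_x\phi,\pa_x\phi),\\
(\phi,\pa_t\phi)|_{t=0}=(\phi_0,\phi_1),
\end{gathered}
\end{align}
for $\phi:\R\times\R\to M$, with random initial data. For the unit sphere $S^n$ the right-hand side is $(|\pa_x\phi|^2-|\pa_t\phi|^2)\phi$. The main example of random data is the Gibbs measure $\mu_\beta$, $\beta>0$, whose formal density is $\exp(-\frac\beta2\int(|\pa_x\phi_0|^2+|\phi_1|^2)\,dx)$. Under $\mu_\beta$, the position $\phi_0$ is a stationary Brownian motion on $M$ with generator $\frac1{2\beta}\Delta_M$. Given $\phi_0$, the velocity $\phi_1$ is $\beta^{-1/2}$ times a white noise tangent to $M$ along $\phi_0$. The Gibbs measure problem is to solve \eqref{wm} globally for almost all such data and to show that $\mu_\beta$ is invariant.

These data are too rough for the deterministic theory, which needs more than half a derivative \cite{KT,MNT}. A Brownian path is $\alpha$-H\"older only for $\alpha<\frac12$, so even the product of $\phi$ with its derivative has no classical meaning.

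Bringmann, L\"uhrmann and Staffilani \cite{BLS} proved probabilistic local well-posedness for Brownian data and every compact $M$. For spheres, Brze\'zniak and Jendrej \cite{BJ} obtained a candidate for the Gibbsian evolution as an accumulation point of a discrete scheme. Bringmann \cite{Bri} then proved global well-posedness and invariance when $M$ is a compact Lie group, through a renormalized finite-dimensional approximation. Among spheres this covers $S^1$ and $S^3$. To our knowledge the problem has remained open for the other spheres, including $S^2$, and no solution theory, even a local one, is known for data rougher than Brownian motion.

We take the fractional noise and the question of variance blowup from Hoshino \cite{Hos}, who studied the KPZ equation within the theory of Hairer \cite{Hai14}. He replaced the white noise $\xi$ by a fractional derivative $\pa_x^\gamma\xi$ and separated two questions. The first is whether the solution is a continuous function of finitely many multilinear expressions in the noise, called the model. This is governed by scaling. The second is whether the model converges. This is governed by variances, and it fails earlier.

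The same two thresholds occur for \eqref{wm}. In normal coordinates $w$ the nonlinearity is cubic to leading order. Under the rescaling $\delta^{\gamma-\frac12}w(\delta t,\delta x)$, which preserves the law of an initial velocity $\pa_x^\gamma\xi$, the cubic term acquires the factor $\delta^{1-2\gamma}$. Hence the problem is subcritical for $\gamma<\frac12$. Our model is a rough path. We construct the solution map in the whole subcritical range, and the model converges for $\gamma<\frac14$.

To state the result, let $M=G/K$ be a symmetric space with base point $o$. We identify $T_oM$ with a subspace $\fp$ of the Lie algebra of $G$, and write $g\cdot p\in T_{go}M$ for the image of $p\in\fp$ under $g\in G$. Let $\xi,\bar\xi$ be $\fp$-valued white noises on $\R$, and let $g_0$ be Haar distributed on $G$, all independent. Take a nonnegative $\rho\in C_c^\infty(\R)$ with integral one. Put $\rho_\e=\e^{-1}\rho(\cdot/\e)$, $\xi_\e=\rho_\e*\xi$ and $\bar\xi_\e=\rho_\e*\bar\xi$. For $a,b\ge0$ we define smooth data by
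\begin{align}\label{data}
f_\e'=af_\e\,\pa_x^\gamma\xi_\e,\quad f_\e(0)=g_0,\qquad
\phi_{0,\e}=f_\e o,\quad \phi_{1,\e}=b\,f_\e\cdot\pa_x^\gamma\bar\xi_\e .
\end{align}
For $a=0$ the position is constant and the velocity is a fractional derivative of white noise. For $\gamma=0$ and $a=b=\beta^{-1/2}$ these data approximate $\mu_\beta$.

\begin{theo}\label{main}
Let $M$ be a compact connected Riemannian symmetric space, and let $\phi_\e$ be the global smooth solution of \eqref{wm} with data \eqref{data}.
\begin{enumerate}
\item Let $0\le\gamma<\frac14$ and $0<\eta<\frac12-\gamma$. As $\e\to0$, $\phi_\e$ converges in probability in $\cC^\eta_\loc(\R^2)$. The limit $\phi$ does not depend on $\rho$.
\item Let $\gamma=0$, $a=b=\beta^{-1/2}$ and $0<\eta<\frac12$. Then $(\phi_\e,\pa_t\phi_\e)$ converges to $(\phi,\pa_t\phi)$ in probability in $C(\R;\cC^\eta_\loc\times\cC^{\eta-1}_\loc)$. The law of $\phi$ is invariant under all translations of $\R^2$, and $(\phi,\pa_t\phi)(t)$ has law $\mu_\beta$ for every $t$. There are measurable maps $S_t$ such that $(\phi,\pa_t\phi)(t)=S_t(\phi_0,\phi_1)$ almost surely, and $S_{t+s}=S_t\circ S_s$ holds $\mu_\beta$-almost everywhere for all $s,t\in\R$.
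\item Let $M=S^n$ with $n\ge2$, $a=0$ and $\frac14\le\gamma<\frac12$. For every $t\ne0$ and $x\in\R$, the variance of the cubic term $\pa_b^3\phi_\e(t,x)|_{b=0}$ tends to infinity as $\e\to0$.
\end{enumerate}
\end{theo}

Part (1) follows from Theorem \ref{solmap} and Proposition \ref{model}. Part (2) combines Proposition \ref{velocity} and Theorem \ref{stationary}. Part (3) is proved in Subsection \ref{quarter}. It shows that $\frac14$ is sharp in the sense of variance blowup, as in \cite{Hos,Hai25,OT}. We do not claim that $\phi_\e$ itself diverges for $\gamma\ge\frac14$. Targets which are not symmetric are outside the scope of our method.

Several ingredients come from other work. The zero curvature form of \eqref{wm} is due to Pohlmeyer \cite{Poh} and Zakharov and Mikhailov \cite{ZM}, and the nonlinear d'Alembert formula goes back to Krichever \cite{Kri}. Brander \cite{Bra} showed that the Birkhoff factorization in this formula always exists for compact groups. In surface theory, the formula was applied to Cauchy problems in \cite{BS} and to surfaces of low differentiability in \cite{DS}. The threshold $H=\frac14$ for fractional Brownian rough paths is due to Coutin and Qian \cite{CQ}; here $H=\frac12-\gamma$. Our proof of invariance uses the pattern of Burke's theorem, as in \cite{OY,CS}, and a lattice in null coordinates, as in \cite{BJ}. The new points are that the d'Alembert formula gives a global solution map on rough paths, and that the two Birkhoff factors of a Brownian transfer matrix are independent (Lemmas \ref{commute} and \ref{burke}).

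Section \ref{notation} fixes notation and recalls rough paths. Section \ref{deterministic} constructs the solution map, and Section \ref{models} treats the convergence of the model. The last two sections concern $\gamma=0$. We prove the convergence of the velocity in Section \ref{secvel} and the invariance in Section \ref{secinv}.

\section{Notation}\label{notation}

We use the null coordinates $u=x+t$ and $v=x-t$, in which \eqref{wm} reads $\nabla_v\pa_u\phi=0$. Smooth data have a unique global smooth solution \cite{Gu}. Increments are written $Z_{x,y}=Z(y)-Z(x)$. For $0<\eta<1$, $\cC^\eta_\loc$ is the space of locally $\eta$-H\"older functions. The space $\cC^{\eta-1}_\loc$ consists of their derivatives on $\R$, with the H\"older seminorms of the primitives.

\subsection{Symmetric spaces}

We write $M=G/K$, where $G\subset U(N)$ is a compact connected group acting by isometries and $K$ is the stabilizer of $o$. The Lie algebra of $G$ splits as $\fk\oplus\fp$, with $[\fk,\fp]\subset\fp$ and $[\fp,\fp]\subset\fk$. The group $K$ acts orthogonally on $\fp$ by conjugation. For the sphere, $G=SO(n+1)$ and $K=SO(n)$.

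We need two standard facts \cite{Hel}. For curves $F(s)\in G$ and $p(s)\in\fp$, the Levi-Civita connection is
\begin{align}\label{LC}
\nabla_s(F\cdot p)=F\cdot\big(p'+[(F^{-1}F')_\fk,p]\big).
\end{align}
If $(e_i)$ is an orthonormal basis of $\fp$, then
\begin{align}\label{ricci}
\sum_j[[e_i,e_j],e_j]=-\sum_lr_{il}e_l,\qquad r_{il}=r_{li},
\end{align}
where $(r_{il})$ is the Ricci tensor.

To $g_0\in G$ and a smooth path $Z=(X,Y):\R\to\fp\oplus\fp$ we associate the data
\begin{align}\label{coding}
f'=f(X'+Y'),\quad f(0)=g_0,\qquad \phi_0=fo,\quad\phi_1=f\cdot(X'-Y').
\end{align}
All smooth data are of this form, with $f$ a horizontal lift of $\phi_0$.

\subsection{Fractional derivatives}

Let $\pa_x^\gamma=(-\pa_x^2)^{\gamma/2}$ with $0\le\gamma<\frac12$. Let $W$ be the primitive of $\pa_x^\gamma\xi$ which vanishes at $0$. Each component of $W_{x,y}$ has variance
\[
\frac1{2\pi}\int_\R|e^{ik(y-x)}-1|^2|k|^{2\gamma-2}\,dk=c_\gamma|y-x|^{1-2\gamma}.
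\]
So $W$ is a multiple of a fractional Brownian motion with Hurst index $H=\frac12-\gamma$. Define $\bar W$ from $\bar\xi$ in the same way, and put
\begin{align}\label{XY}
X=\tfrac12(aW+b\bar W),\qquad Y=\tfrac12(aW-b\bar W).
\end{align}
Then \eqref{data} is \eqref{coding} for the path $Z_\e=(X_\e,Y_\e)=\rho_\e*(X,Y)$.

\subsection{Rough paths}

For a smooth path $Z$ and $x\le y$, let
\[
Z^{(n)}_{x,y}=\int_{x<s_1<\dots<s_n<y}dZ(s_1)\otimes\dots\otimes dZ(s_n).
\]
For $0<\alpha<1$, the space $\cR^\alpha$ of geometric rough paths is the completion of the smooth paths, modulo constants, for the distances
\[
\max_{1\le n\le1/\alpha}\ \sup_{x<y\in I}|y-x|^{-n\alpha}\,|Z^{(n)}_{x,y}-\tilde Z^{(n)}_{x,y}|,
\]
where $I$ runs over the compact intervals. We use the extension theorem of Lyons \cite[Theorems 2.2.1 and 2.2.2]{Lyo}.

\begin{prop}\label{lyons}
For every $n\ge1$, $Z^{(n)}_{x,y}$ extends continuously to $\cR^\alpha$, locally uniformly in $x\le y$. On each bounded subset of $\cR^\alpha$ and each compact interval, there is $C$ such that
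\[
|Z^{(n)}_{x,y}|\le\frac{C^n|y-x|^{n\alpha}}{\Gamma(1+n\alpha)}\qquad(n\ge1).
\]
\end{prop}

\section{The solution map}\label{deterministic}

Nothing in this section is random.

\subsection{Loop groups}

Let $\cG$ be the set of holomorphic maps $g:\C\setminus\{0\}\to\C^{N\times N}$ such that $g(\la)\in G$ for all real $\la\neq0$. Put $g^\sharp(\la)=g(\bar\la)^*$. Every $g\in\cG$ satisfies $g^\sharp g=I$ for real $\la$, and hence for all $\la$. Thus $\cG$ is a Polish group for locally uniform convergence.

Let $\cG_+$ be the closed subgroup of those $g$ which extend holomorphically to $0$ with $g(0)\in K$. Define $\cG_-$ in the same way at $\infty$. By Liouville's theorem, $\cG_+\cap\cG_-=K$.

Let $\cW$ be the Banach algebra of matrix series $\sum_{k\in\Z}c_k\la^k$ with $\sum|c_k|<\infty$. Let $\cW_+$ and $\cW_-$ be the subalgebras with only nonnegative and only nonpositive powers, and let $\cW_\pm^\times$ be their groups of units. Restriction to $|\la|=1$ embeds $\cG$ continuously in $\cW$.

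Put $\cO=\cW_+^\times\cW_-^\times$. Each $g\in\cO$ has a unique factorization
\[
g=g_+g_-,\qquad g_\pm\in\cW_\pm^\times,\qquad g_+(0)=I.
\]
The derivative of the product map is
\[
(\dot g_+,\dot g_-)\mapsto g_+(g_+^{-1}\dot g_++\dot g_-g_-^{-1})g_-,
\]
which is an isomorphism from $\la\cW_+\oplus\cW_-$ to $\cW$. By the inverse function theorem, $\cO$ is open and $g\mapsto g_\pm$ is analytic on $\cO$.

The next lemma is a version of Brander's theorem \cite{Bra}.

\begin{lemm}\label{birkhoff}
We have $\cG\subset\cO$. The set $\cG_+\cG_-$ is closed in $\cG$, and $g\mapsto g_\pm$ is continuous from this set to $\cG_\pm$.
\end{lemm}

\begin{proof}
By the theorem of Gohberg and Krein \cite{GK}, every invertible $g\in\cW$ can be written $g=p\Lambda q$, with $p\in\cW_+^\times$, $q\in\cW_-^\times$ and $\Lambda=\operatorname{diag}(\la^{k_1},\dots,\la^{k_N})$, $k_j\in\Z$. The operation $\sharp$ preserves $\cW_\pm$ and fixes $\Lambda$. For $g\in\cG$, the identity $g^\sharp g=I$ therefore gives
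\[
\Lambda\,p^\sharp p\,\Lambda=(qq^\sharp)^{-1}\in\cW_-^\times.
\]
In the $j$-th diagonal entry on the left, the coefficient of $\la^{2k_j}$ is the squared length of the $j$-th column of $p(0)$. It is positive, so $k_j\le0$. The winding numbers of the determinants of the two sides give $\sum_jk_j=0$. Hence $\Lambda=I$ and $g\in\cO$.

Suppose that $g^j\in\cG_+\cG_-$ converges to $g$ in $\cG$. Since $K\subset\cG_\pm$, we have $g^j_\pm\in\cG_\pm$. Since $g\in\cO$, we have $g^j_\pm\to g_\pm$ in $\cW_\pm^\times$. So $g_+^j$ and its inverse converge uniformly on $|\la|\le1$, and $g_-^j$ and its inverse converge uniformly on $|\la|\ge1$. The identities $g^j_+=g^j(g^j_-)^{-1}$ and $g^j_-=(g^j_+)^{-1}g^j$ give locally uniform convergence on the rest of $\C\setminus\{0\}$. As $\cG_\pm$ are closed, the lemma follows.
\end{proof}

If $g,h\in\cG$ and $h^{-1}g\in\cG_+\cG_-$, then $g\cG_-$ and $h\cG_+$ meet in exactly one coset of $K$, namely
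\begin{align}\label{meet}
g\cG_-\cap h\cG_+=h\,(h^{-1}g)_+K.
\end{align}
Evaluation at $\la=1$ maps $\cG/K$ to $G/K=M$.

\subsection{The d'Alembert formula}

For a smooth path $Z=(X,Y)$, define the transfer matrix $T:\R\to\cG$ by
\begin{align}\label{T}
T'=T(\la X'+\la^{-1}Y'),\qquad T(0)=g_0.
\end{align}

\begin{prop}\label{dalembert}
Let $\phi$ be the smooth solution of \eqref{wm} with data \eqref{coding}. Then $T(v)^{-1}T(u)\in\cG_+\cG_-$ for all $u,v$, and
\begin{align}\label{formula}
\phi=\Phi|_{\la=1},\qquad\text{where}\quad\Phi(u,v)=T(u)\cG_-\cap T(v)\cG_+\in\cG/K.
\end{align}
\end{prop}

\begin{proof}
Take a smooth $F:\R^2\to G$ with $Fo=\phi$ and $F|_{t=0}=f$, for instance by lifting horizontally in $t$. Write
\[
F^{-1}\pa_uF=A_0+A_1,\qquad F^{-1}\pa_vF=B_0+B_1,
\]
with $A_0,B_0\in\fk$ and $A_1,B_1\in\fp$. The two components of the Maurer--Cartan equation are
\begin{gather*}
\pa_uB_0-\pa_vA_0+[A_0,B_0]+[A_1,B_1]=0,\\
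\pa_uB_1+[A_0,B_1]=\pa_vA_1+[B_0,A_1].
\end{gather*}
By \eqref{LC} and $\nabla_v\pa_u\phi=0$, both sides of the second equation vanish. These three identities are the compatibility conditions, for all $\la\neq0$, of the system
\begin{align}\label{lax}
\pa_u\mathbf F=\mathbf F(A_0+\la A_1),\qquad\pa_v\mathbf F=\mathbf F(B_0+\la^{-1}B_1),\qquad\mathbf F(0,0)=g_0.
\end{align}
So it has a solution $\mathbf F:\R^2\to\cG$, and $\mathbf F|_{\la=1}=F$.

On the line $u=v$, \eqref{coding} gives $A_0+B_0=0$, $A_1=X'$ and $B_1=Y'$. Hence $\mathbf F(x,x)=T(x)$. The coefficient of the first equation in \eqref{lax} is entire in $\la$ and lies in $\fk$ at $\la=0$. Integrating it from $(v,v)$ to $(u,v)$ gives $\mathbf F(u,v)\in T(v)\cG_+$. Likewise, the second equation gives $\mathbf F(u,v)\in T(u)\cG_-$. Thus $\Phi=\mathbf FK$.
\end{proof}

\subsection{Extension to rough paths}

Let $\iota$ be the homomorphism from the tensor algebra of $\fp\oplus\fp$ to matrix Laurent polynomials with $\iota(p,q)=\la p+\la^{-1}q$. Iterating \eqref{T} gives
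\begin{align}\label{series}
T(x)^{-1}T(y)=I+\sum_{n\ge1}\iota\big(Z^{(n)}_{x,y}\big),\qquad x\le y.
\end{align}
By Proposition \ref{lyons}, this series and $T(0)=g_0$ define $T:\R\to\cG$ for every $\mathbf Z\in\cR^\alpha$.

\begin{theo}\label{solmap}
Let $0<\eta<\alpha<1$. For every $(g_0,\mathbf Z)\in G\times\cR^\alpha$, formula \eqref{formula} defines a map $\phi\in\cC^\alpha_\loc(\R^2;M)$. The map $(g_0,\mathbf Z)\mapsto\phi$ is continuous from $G\times\cR^\alpha$ to $\cC^\eta_\loc(\R^2)$. It is the unique continuous extension of the classical solution map.
\end{theo}

\begin{proof}
Let $(g_0^j,\mathbf Z^j)\to(g_0,\mathbf Z)$, and fix a compact interval $J$. By Proposition \ref{lyons} and \eqref{series}, $T^j\to T$ in $\cG$, uniformly on $J$. Moreover $T^j$ and $(T^j)^{-1}=(T^j)^\sharp$ are bounded in $\cC^\alpha(J;\cW)$.

First choose the $\mathbf Z^j$ smooth. Proposition \ref{dalembert} and Lemma \ref{birkhoff} give $T(v)^{-1}T(u)\in\cG_+\cG_-$. So $\Phi$ is well defined, and by \eqref{meet}
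\[
\phi=\Big(T(v)\big(T(v)^{-1}T(u)\big)_+\Big)\Big|_{\la=1}\,o.
\]
Now let the sequence be arbitrary. The loops $T^j(v)^{-1}T^j(u)$ and $T(v)^{-1}T(u)$, with $u,v\in J$ and $j\ge1$, form a compact subset of $\cO$. The analytic map $g\mapsto g_+$ is Lipschitz on this set. Hence $\phi^j$ is bounded in $\cC^\alpha(J^2)$ and converges uniformly to $\phi$. Interpolation gives convergence in $\cC^\eta(J^2)$. Uniqueness holds because smooth paths are dense.
\end{proof}

\begin{rem}
The limit satisfies the conservation form of \eqref{wm}. Put $\mathcal J(g\cdot p)=\Ad_gp$. For the sphere, $\mathcal J(\pa\phi)$ is the angular momentum $\pa\phi\wedge\phi$. The function $\psi=(\pa_\la\mathbf F)\mathbf F^{-1}|_{\la=1}$ depends only on $\Phi$, so it depends continuously on $\mathbf Z$, locally uniformly on $\R^2$. For smooth data, \eqref{lax} gives $\pa_x\psi=\mathcal J(\pa_t\phi)$ and $\pa_t\psi=\mathcal J(\pa_x\phi)$. Hence these currents extend continuously to $\cR^\alpha$ as distributions, and $\pa_t\mathcal J(\pa_t\phi)=\pa_x\mathcal J(\pa_x\phi)$.
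\end{rem}

\section{Convergence of the model}\label{models}

\subsection{The case $\gamma<\frac14$}

We use the following known result. The limit was constructed in \cite{CQ}, and mollifier approximations are treated in \cite[Chapter 15]{FV}.

\begin{prop}\label{model}
Let $V$ be a finite-dimensional fractional Brownian motion with independent components and Hurst index $H\in(\frac14,\frac12]$. Let $\frac14<\alpha<H$. Then $\rho_\e*V$ converges in probability in $\cR^\alpha$ to a limit which does not depend on $\rho$. For $H=\frac12$ the limit is given by the iterated Stratonovich integrals.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main} (1)]
Choose $\alpha$ with $\max(\eta,\frac14)<\alpha<\frac12-\gamma$. Apply Proposition \ref{model} to $(W,\bar W)$. Since \eqref{XY} is linear, $Z_\e$ converges in probability in $\cR^\alpha$. Now apply Theorem \ref{solmap}.
\end{proof}

\begin{rem}
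The limit is not tied to the scheme \eqref{data}. For example, let $V,\bar V$ be independent Brownian motions in $\R^D$, and let $P(y)$ be the orthogonal projection onto $T_yM$. Consider the extrinsic approximation
\[
\phi_{0,\e}'=P(\phi_{0,\e})V_\e',\qquad\phi_{1,\e}=P(\phi_{0,\e})\bar V_\e',
\]
which is of the type used in \cite{BLS}. The corresponding $(f_\e,X_\e,Y_\e)$ in \eqref{coding} solves an equation with smooth vector fields driven by $(V_\e,\bar V_\e)$. By Lyons' continuity theorem, $(X_\e,Y_\e)$ converges in $\cR^\alpha$, $\frac13<\alpha<\frac12$, to the Stratonovich lift of its limit. So Theorem \ref{solmap} gives the same solution for the same limiting data.
\end{rem}

\subsection{The case $\gamma\ge\frac14$}\label{quarter}

\begin{proof}[Proof of Theorem \ref{main} (3)]
By symmetry we may take $t>0$ and $g_0=I$, with $o$ the north pole. Put $V=\frac12\bar W$ and $V_\e=\rho_\e*V$. For fixed $\e$ and small $b$, on any compact set we have $\phi_\e=(w,\sqrt{1-|w|^2})$, where $w\in\R^n$ is smooth and odd in $b$. Insert $w=bw_1+b^3w_3+O(b^5)$ into $\pa_u\pa_v\phi=-\langle\pa_u\phi,\pa_v\phi\rangle\phi$. This gives
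\[
w_1=V_\e(u)-V_\e(v),\qquad\pa_u\pa_vw_3=\langle V_\e'(u),V_\e'(v)\rangle\,w_1,
\]
and $w_3$ has zero Cauchy data. So the first component of $w_3$ is $-\sum_{i=1}^nI_i$, where
\[
I_i=\int_\R h^i_\e\,dV^1_\e,\qquad h^i_\e(y)=\mathbf 1_{[v,u]}(y)\,(V^i_\e)_{v,y}\,(V^i_\e)_{y,u}.
\]

Each $I_i$ is centered, and $I_1=\frac16((V^1_\e)_{v,u})^3$ is bounded in $L^2$. Given $V^1$, the variables $I_2,\dots,I_n$ are independent and identically distributed, so $\E I_iI_j\ge0$ for $i,j\ge2$. It therefore suffices to show that $\E I_2^2\to\infty$.

Given $V^2$, the variable $I_2$ is Gaussian with variance $\frac14\|\pa_x^\gamma(\check\rho_\e*h_\e^2)\|_{L^2}^2$, where $\check\rho_\e(y)=\rho_\e(-y)$. Almost surely, $\check\rho_\e*h^2_\e$ converges pointwise to $h(y)=\mathbf 1_{[v,u]}(y)V^2_{v,y}V^2_{y,u}$. The Gagliardo formula for the Sobolev seminorm and Fatou's lemma give
\[
\liminf_{\e\to0}\E I_2^2\ge c\iint\frac{\E|h(y')-h(y)|^2}{|y-y'|^{1+2\gamma}}\,dy\,dy'.
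\]
For $y,y'\in[v,u]$ we have
\[
h(y')-h(y)=V^2_{y,y'}\,\big(V^2(u)+V^2(v)-V^2(y)-V^2(y')\big).
\]
At $y=y'=x$, the variance of the last factor is a positive multiple of $4t^{2H}-(2t)^{2H}>0$. So it is bounded below for $y,y'$ in an interval $J$ around $x$. Centered jointly Gaussian variables satisfy $\E[U_1^2U_2^2]\ge\E U_1^2\,\E U_2^2$. Hence the double integral is at least a positive multiple of $\iint_{J^2}|y-y'|^{-4\gamma}dy\,dy'$, which is infinite for $\gamma\ge\frac14$.
\end{proof}

\section{Convergence of the velocity}\label{secvel}

From now on $\gamma=0$ and $a=b=\beta^{-1/2}$. Then $X$ and $Y$ are independent Brownian motions in $\fp$, with variance $\frac1{2\beta}$ per unit length in each component. Fix $\alpha$ with $\max(\eta,\frac13)<\alpha<\frac12$.

To restrict $\pa_t\phi$ to a fixed time, we add one family of integrals to the model:
\[
\A^\tau_{u,u'}=\int_u^{u'}Y_{u-\tau,s-\tau}\otimes dX(s),\qquad\tau\in\R.
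\]
Define $\A^{\e,\tau}$ in the same way from $(X_\e,Y_\e)$.

\begin{lemm}\label{area}
The field $\A$ has a continuous version such that, for every compact interval $J$, the quantity $\sup_{\tau\in J}\sup_{u<u'\in J}|u'-u|^{-2\alpha}|\A^\tau_{u,u'}|$ is almost surely finite. The same quantity for $\A^{\e,\tau}-\A^\tau$ tends to $0$ in probability.
\end{lemm}

\begin{proof}
Put $\ell=u'-u$ and $k^\tau(s)=\mathbf 1_{[u,u']}(s)Y_{u-\tau,s-\tau}$, and define $k^\tau_\e$ from $Y_\e$. Given $Y$, the variables $\A^\tau_{u,u'}$ and $\A^{\e,\tau}_{u,u'}$ are the Wiener integrals of $k^\tau$ and $\check\rho_\e*k^\tau_\e$ against $X$. With norms in $L^2(\R)$, and uniformly in $\e\ge0$, the Brownian covariance gives
\begin{align*}
\E\|k_\e^\tau\|^2&\lesssim\ell^2,&
\E\|k_\e^\tau-k_\e^{\tau'}\|^2&\lesssim\ell\min(\ell,|\tau-\tau'|),\\
\E\|k_\e^\tau-k^\tau\|^2&\lesssim\ell\min(\ell,\e),&
\E\|k^\tau(\cdot+y)-k^\tau\|^2&\lesssim\ell\min(\ell,|y|).
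\end{align*}
Let $0<\kappa<\frac12-\alpha$ and $\Delta^\tau=\A^{\e,\tau}_{u,u'}-\A^\tau_{u,u'}$. Moments are equivalent in the second Wiener chaos, so for every $p<\infty$
\[
\|\Delta^\tau\|_{L^p}\lesssim\e^\kappa\ell^{1-2\kappa},\qquad
\|\Delta^\tau-\Delta^{\tau'}\|_{L^p}\lesssim\e^\kappa\ell^{1-2\kappa}|\tau-\tau'|^\kappa.
\]
Kolmogorov's criterion in $\tau$ gives $\|\sup_{\tau\in J}|\Delta^\tau|\|_{L^p}\lesssim\e^\kappa\ell^{1-2\kappa}$. The same bound without $\e^\kappa$ holds for $\A^\tau_{u,u'}$.

Since $2\alpha<1-2\kappa$, a union bound with large $p$ proves both claims for dyadic intervals $[u,u']$. A general interval is a union of dyadic ones, at most two of each length. We sum over these using Chen's relation
\[
\A^\tau_{u,u''}=\A^\tau_{u,u'}+\A^\tau_{u',u''}+Y_{u-\tau,u'-\tau}\otimes X_{u',u''},
\]
as in \cite[Section 3.1]{FH}. The product terms are controlled uniformly in $\tau$, because $(X_\e,Y_\e)\to(X,Y)$ in $\cC^\alpha_\loc$.
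\end{proof}

\begin{prop}\label{velocity}
The pair $(\phi_\e,\pa_t\phi_\e)$ converges to $(\phi,\pa_t\phi)$ in probability in $C(\R;\cC^\eta_\loc\times\cC^{\eta-1}_\loc)$. At $t=0$ the limit has law $\mu_\beta$.
\end{prop}

\begin{proof}
The convergence of $\phi_\e$ and $\pa_x\phi_\e$ follows from Theorem \ref{main} (1). Since $\pa_t=2\pa_u-\pa_x$, it remains to treat $\pa_u\phi_\e$.

We first find a formula for this derivative. For $g,h\in\cW$ with $h$ invertible and $m=h^{-1}g\in\cO$, put
\[
\mathcal N(g,h)=g\,m_-^{-1}\,m_-(\infty).
\]
This map is analytic. Replacing $h$ by $he^{\la p}$ with $p\in\fp$ does not change $m_-$. Therefore
\begin{align}\label{null}
D_h\mathcal N(g,h)[h\la p]=0\qquad(p\in\fp).
\end{align}

For smooth data let $\mathbf N=\mathcal N(T(u),T(v))$. Then $\mathbf N\in\Phi(u,v)$, so $\mathbf N=\mathbf Fk$ for a smooth $K$-valued $k$. By \eqref{lax}, $\mathbf N^{-1}\pa_u\mathbf N=\tilde A_0+\la\tilde A_1$ with $\tilde A_0\in\fk$ and $\tilde A_1\in\fp$. On the other hand $\mathbf N=T(u)q$ with $q\in\cG_-$ and $q(\infty)=I$. By \eqref{T}, the coefficient of $\la$ in $\mathbf N^{-1}\pa_u\mathbf N$ is then $X'(u)$. Hence
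\[
\pa_u\phi=\mathbf N|_{\la=1}\cdot X'(u)=:\Theta(u,v)X'(u).
\]
The linear map $\Theta(u,v):\fp\to\R^D$ is a fixed smooth function of $\mathcal N(T(u),T(v))$.

Every sequence $\e\to0$ has a subsequence along which the convergences in Proposition \ref{model} and Lemma \ref{area} hold almost surely. Fix such a subsequence, a realization, and a compact range of $(t,x)$. We omit the index $\e$. All constants below are uniform in $\e$, by the compactness used in the proof of Theorem \ref{solmap}.

By \eqref{series}, for small $y>0$,
\[
T(u+y)=T(u)\big(I+\la X_{u,u+y}+\la^{-1}Y_{u,u+y}+O(y^{2\alpha})\big)\quad\text{in }\cW.
\]
Taylor's formula now gives
\[
\Theta(u+y,v+y)=\Theta+\Theta_1X_{u,u+y}+\Theta_2Y_{u,u+y}+\Theta_3Y_{v,v+y}+O(y^{2\alpha}).
\]
There is no term in $X_{v,v+y}$, because of \eqref{null}. The coefficients are smooth functions of $(T(u),T(v))$, so they are bounded in $\cC^\alpha$ and converge uniformly. The sewing lemma \cite[Lemma 4.2]{FH} yields
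\begin{align*}
\int_x^{x+y}\pa_u\phi(t,s)\,ds
={}&\Theta X_{u,u+y}+\Theta_1X^{(2)}_{u,u+y}\\
&+\Theta_2\A^0_{u,u+y}+\Theta_3\A^{2t}_{u,u+y}+O(y^{3\alpha}).
\end{align*}
So the primitives of $\pa_u\phi_\e(t,\cdot)$ are bounded in $\cC^\alpha$, uniformly in $t$. The four explicit terms converge uniformly as $\e\to0$. Summing over a partition of mesh $y$ leaves an error $O(y^{3\alpha-1})$, and $3\alpha>1$. Hence the primitives are uniformly Cauchy in $(t,x)$. By interpolation, $\pa_u\phi_\e$ converges in $C(\R;\cC^{\eta-1}_\loc)$. The limit must be $\pa_u\phi$, so the whole family converges in probability.

At $t=0$ we have $\phi_0=fo$, where $f=T|_{\la=1}$ solves $df=\beta^{-1/2}f\circ dW$. This is the usual construction of Brownian motion on $M$, and $\phi_0(0)=g_0o$ is uniform. Conditioning on $(g_0,W)$ and using the isometry for Wiener integrals, we get $\phi_{1,\e}\to\beta^{-1/2}f\cdot\bar\xi$. Thus $(\phi_0,\phi_1)$ has law $\mu_\beta$.
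\end{proof}

\section{Invariance of the Gibbs measure}\label{secinv}

Fix $h>0$. We shall see that the restriction of $\Phi$ to the lattice $(u,v)\in(h\Z)^2$ obeys an exact recursion, and that this recursion preserves a product measure.

Let $T^+$, $T^-$ and $T^0$ be the values at $x=h$ of the solutions, started from $I$, of
\[
dT=T\circ\la\,dX,\qquad dT=T\circ\la^{-1}dY,\qquad dT=T\circ(\la\,dX+\la^{-1}dY).
\]
They are given by series as in \eqref{series}, and lie in $\cG_+$, $\cG_-$ and $\cG$. Let $k$ be an independent Haar variable on $K$. Denote the laws of $T^+k$, $T^-k$ and $T^0k$ by $\nu_+$, $\nu_-$ and $\nu$. The laws of $T^\pm$ and $T^0$ are invariant under conjugation by $K$. So $\nu_\pm$ and $\nu$ are invariant under both left and right multiplication by $K$.

\begin{lemm}\label{commute}
We have $\nu_+*\nu_-=\nu=\nu_-*\nu_+$.
\end{lemm}

\begin{proof}
Evaluation at the nonzero rationals is a continuous injection of the Polish space $\cG$ into a countable power of $G$. Hence these evaluations generate the Borel $\sigma$-field. By the Peter--Weyl theorem, it suffices to compare the integrals of $\pi(g)=\pi(g(\la_1),\dots,g(\la_n))$. Here the $\la_j$ are real and nonzero, and $\pi$ is a finite-dimensional unitary representation of $G^n$.

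Put
\[
P_i=d\pi(\la e_i),\qquad Q_i=d\pi(\la^{-1}e_i),\qquad R_{ij}=[P_i,Q_j]=d\pi([e_i,e_j]),
\]
and
\[
L_+=\sum_iP_i^2,\qquad L_-=\sum_iQ_i^2,\qquad\Pi=\int_K\pi(k)\,dk.
\]
Since $K$ acts orthogonally on $\fp$, the matrices $L_\pm$ commute with the projection $\Pi$. With $s=h/(4\beta)$, It\^o's formula gives
\[
\int\pi\,d\nu_\pm=e^{sL_\pm}\Pi,\qquad\int\pi\,d\nu=e^{s(L_++L_-)}\Pi.
\]
So it is enough to prove that $[L_+,L_-]\Pi=0$.

We have $R_{ij}\Pi=0$, because $[e_i,e_j]\in\fk$. By \eqref{ricci},
\[
\sum_i[R_{ij},P_i]=\sum_lr_{jl}P_l,\qquad\sum_j[R_{ij},Q_j]=-\sum_lr_{il}Q_l.
\]
The first identity gives
\[
[L_+,Q_j]=\sum_i(P_iR_{ij}+R_{ij}P_i)=2\sum_iP_iR_{ij}+\sum_lr_{jl}P_l.
\]
Using also $Q_jP_l\Pi=P_lQ_j\Pi$, we obtain
\begin{align*}
[L_+,L_-]\Pi&=\sum_j\big([L_+,Q_j]Q_j+Q_j[L_+,Q_j]\big)\Pi\\
&=2\sum_{i,j}P_i[R_{ij},Q_j]\Pi+\sum_{j,l}r_{jl}(P_lQ_j+Q_jP_l)\Pi\\
&=-2\sum_{i,l}r_{il}P_iQ_l\Pi+2\sum_{j,l}r_{jl}P_lQ_j\Pi.
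\end{align*}
This vanishes because the Ricci tensor is symmetric.
\end{proof}

\begin{lemm}\label{burke}
Let $g$ have law $\nu$, and let $k$ be an independent Haar variable on $K$. Then $(g_+k,k^{-1}g_-)$ has law $\nu_+\otimes\nu_-$.
\end{lemm}

\begin{proof}
By Lemma \ref{commute} we may take $g=pq$, where $(p,q)$ has law $\nu_+\otimes\nu_-$ and is independent of $k$. Uniqueness of the factorization gives $g_+=p\,p(0)^{-1}$ and $g_-=p(0)q$. The variable $k'=p(0)^{-1}k$ is Haar distributed and independent of $(p,q)$, and
\[
(g_+k,k^{-1}g_-)=(pk',k'^{-1}q).
\]
By the $K$-invariance of $\nu_\pm$, this pair has the law of $(p,q)$.
\end{proof}

\begin{theo}\label{stationary}
The law of $\phi$ is invariant under all translations of $\R^2$.
\end{theo}

\begin{proof}
Let $k^n_j$, for $n\ge0$ and $j\in\Z$, be Haar variables on $K$, independent of each other and of $(g_0,X,Y)$. By induction on $n$ we construct representatives
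\[
F^n_j\in\Phi\big((j+n)h,jh\big),\qquad j\in\Z,
\]
whose increments $g^n_j=(F^n_j)^{-1}F^n_{j+1}$, $j\in\Z$, are independent with law $\nu$. The row $n$ lies at time $t=nh/2$.

Put $F^0_j=T(jh)k^0_j$. The loops $U_j=T(jh)^{-1}T((j+1)h)$ are independent copies of $T^0$, and
\[
g^0_j=\big((k^0_j)^{-1}U_jk^0_j\big)\big((k^0_j)^{-1}k^0_{j+1}\big).
\]
Given all the $k^0_j$, the first factors are again independent copies of $T^0$. The second factors are independent Haar variables. This proves the claim for $n=0$.

Given the row $n$, put
\[
p_j=(g^n_j)_+k^{n+1}_j,\qquad q_j=(k^{n+1}_j)^{-1}(g^n_j)_-,\qquad F^{n+1}_j=F^n_jp_j=F^n_{j+1}q_j^{-1}.
\]
Then $F^{n+1}_j$ lies in
\[
F^n_{j+1}\cG_-\cap F^n_j\cG_+=T((j+n+1)h)\cG_-\cap T(jh)\cG_+,
\]
as required. By Lemma \ref{burke}, all the $p_j$ and $q_j$ are independent, with laws $\nu_+$ and $\nu_-$. The new increments are
\[
g^{n+1}_j=p_j^{-1}g^n_j\,p_{j+1}=q_jp_{j+1}.
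\]
They are independent, with law $\nu_-*\nu_+=\nu$. This completes the induction.

Any one row determines $\Phi$ on the whole lattice. Indeed, for $n\ge0$ and $i,j,m\in\Z$, \eqref{formula} gives
\[
\Phi\big((i+m+n)h,(j+m)h\big)=F^n_{i+m}\cG_-\cap F^n_{j+m}\cG_+.
\]
Factor out $F^n_m$ on the left and evaluate at $\la=1$. In null coordinates we get
\[
\phi\big((i+m+n)h,(j+m)h\big)=F^n_m(1)\,\Psi_{ij}\big((g^n_{m+l})_{l\in\Z}\big),
\]
where the measurable maps $\Psi_{ij}$ do not depend on $m$ or $n$.

By construction, $g_0^{-1}F^n_m$ and all the increments are functions of $(X,Y)$ and the variables $k^{n'}_j$ only. Hence $F^n_m(1)$ is Haar distributed on $G$ and independent of the increments. The joint law of the right-hand side, as $(i,j)$ varies, is therefore the same for all $m$ and $n$.

The shifts $((m+n)h,mh)$ generate the lattice. So the restriction of $\phi$ to $(h\Z)^2$ is stationary. Taking $h=2^{-l}$ for all $l\ge1$ and using the continuity of $\phi$ proves the theorem.
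\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Proposition \ref{velocity} gives the convergence and the law at $t=0$. It also shows that $(\phi,\pa_t\phi)(t)$ is a fixed measurable function of $\phi(t+\cdot,\cdot)$. By Theorem \ref{stationary}, the process $t\mapsto(\phi,\pa_t\phi)(t)$ is stationary, so its law is $\mu_\beta$ at every time.

It remains to construct $S_t$. For $k\in K$, replacing $(g_0,W,\bar W)$ by $(g_0k,\Ad_k^{-1}W,\Ad_k^{-1}\bar W)$ does not change the data \eqref{data}. Choose $k$ as a measurable function of $g_0$ so that $g_0k$ depends only on $\phi_0(0)=g_0o$. After this replacement, $W$ and $\bar W$ are still independent Brownian motions, independent of the initial frame.

Now $f$ is the stochastic horizontal lift of $\phi_0$, and $\beta^{-1/2}W$ is its anti-development. Both are measurable functions of $\phi_0$. The process $\beta^{-1/2}\bar W$ is the stochastic integral of $f^{-1}$ against the primitive of $\phi_1$. Hence $\phi$ is almost surely a measurable function of $(\phi_0,\phi_1)$, and this defines $S_t$. By stationarity,
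\[
(\phi,\pa_t\phi)(s+t)=S_t\big((\phi,\pa_t\phi)(s)\big)
\]
almost surely, which is the group property.
\end{proof}

\end{document}
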